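\documentclass[11pt]{amsart}

\usepackage{latexsym, amssymb, amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\fu}{\mathfrak{u}}

\title[The Penrose inequality with angular momentum]{On the Penrose inequality with angular momentum for asymptotically anti-de Sitter initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

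\begin{document}

\begin{abstract}
We prove the sharp Penrose inequality with angular momentum, whose equality case is Kerr anti-de Sitter, for maximal asymptotically anti-de Sitter initial data with horizon larger than the anti-de Sitter radius and small angular momentum. The data need not have any symmetry and need not be close to a model. We use a nonlinear Dirac equation and a modification of Witten's identity that is exact on the rotating models.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M^3,g,k)$ be an initial data set for the Einstein equations with cosmological constant $-3$, with one end on which $g$ approaches the hyperbolic metric and $k$ tends to zero. Such data have a total \textit{energy} $E$ and a total \textit{angular momentum} $J$. The dominant energy condition implies $E\geq |J|$ \cite{CMT}, which extends the Positive Mass Theorem of X. Wang \cite{W} and of P. Chru\'sciel and M. Herzlich \cite{CH}.

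If $\partial M$ is a horizon of area $A=4\pi r_A^2$, the \textit{Penrose Conjecture} predicts
\begin{equation}\label{pen0}
 E\geq \tfrac12\,(r_A+r_A^3),
\end{equation}
with equality for the Schwarzschild anti-de Sitter spaces. The asymptotically flat Riemannian analogue is due to G. Huisken and T. Ilmanen \cite{HI} and H. Bray \cite{B}, and A. Neves \cite{N} showed that the first of these proofs does not carry over. Inequality (\ref{pen0}) was obtained for certain graphs by L. L. de Lima and F. Gir\~ao \cite{LG}, for small time-symmetric perturbations of the models by L. Ambrozio \cite{A}, and for a class of maximal perturbations by M. Khuri and J. Kopi\'nski \cite{KK}. Proofs of the general case appear in two recent preprints of OpenAI \cite{O1,O2}.

None of these results detects rotation. Penrose's heuristic argument compares the data with the \textit{Kerr anti-de Sitter} black hole that has the same area and angular momentum, and this leads to the stronger inequality
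\begin{equation}\label{penJ}
 E^2\geq \tfrac14\,(r_A+r_A^3)^2+\bigl(1+r_A^{-2}\bigr)J^2
\end{equation}
(see \cite{GPP2,DG} for this circle of conjectures). In the asymptotically flat setting such an inequality requires axial symmetry, because angular momentum can otherwise be added at no cost in energy \cite{HSW}. The axisymmetric version is proved in the preprint \cite{O3}. With a negative cosmological constant, the bound $E\geq|J|$ suggests that no symmetry is needed as long as the angular velocity $\Omega$ of the comparison black hole obeys the Hawking--Reall bound $|\Omega|<1$ \cite{HR}. Beyond that bound there are perturbations of negative canonical energy \cite{GHIW}, and by the correspondence of S. Hollands and R. Wald \cite{HW} one expects (\ref{penJ}) to fail. As far as we know, (\ref{penJ}) has not been proved for any $J\neq0$, even for axisymmetric data.

We call \textit{admissible} the maximal data that satisfy the dominant energy condition, the usual decay conditions, and have boundary of non-positive mean curvature. The letter $A$ denotes the least area needed to enclose $\partial M$, which is $|\partial M|$ when the boundary is an outermost minimal surface. Precise definitions are in Section \ref{S2}. Our results are as follows (Theorems \ref{free} and \ref{penrose}).

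\begin{theorem*}
Let $I\subset(1,+\infty)$ be a compact interval. There are $\Omega_0>0$ and $J_0>0$ such that every admissible data set has the following properties.
\begin{itemize}
\item[$i)$] Let $r_0\in I$, $\kappa=(1+3r_0^2)/(2r_0)$ and $|\Omega|\leq\Omega_0$. Let $E_\Omega$, $J_\Omega$, $A_\Omega$ be the energy, angular momentum and area of the large Kerr anti-de Sitter black hole with surface gravity $\kappa$ and angular velocity $\Omega$. Then
\begin{equation}\label{freeineq}
 E-\Omega J-\frac{\kappa A}{8\pi}\ \geq\ E_\Omega-\Omega J_\Omega-\frac{\kappa A_\Omega}{8\pi}.
\end{equation}
\item[$ii)$] (The Penrose inequality with angular momentum). If $r_A\in I$ and $|J|\leq J_0$, then (\ref{penJ}) holds.
\end{itemize}
In both cases the corresponding Kerr anti-de Sitter exterior attains equality. Conversely, if equality holds, then the complement of a compact subset of $(M,g,k)$ is isometric to the whole open exterior of that black hole.
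\end{theorem*}

The constants depend only on $I$. The topology of $M$ and the number of boundary components are arbitrary, and part $i)$ assumes nothing about $A$ or $J$. Part $i)$ says that these black holes are the global minimizers of the free energy. The condition $r_0>1$ is the one found by S. Hawking and D. Page \cite{HP}: for $r_0<1$ and $\Omega=0$ the hyperbolic space violates (\ref{freeineq}). We do not obtain the whole expected range of (\ref{penJ}). The number $J_0$ is not explicit, and rapid rotation, the case $r_A\leq1$ and non-maximal data remain open. The case $J=0$ of $ii)$ is contained in \cite{O1,O2}, which we do not use.

Witten's argument \cite{Wi} expresses $E$ as the flux of a vector field built from a spinor $\psi$. We add to it an algebraic function of $\psi$ that solves a Hamilton--Jacobi inequality. The sum has flux at least $\kappa A$ through the horizon, and it has non-negative divergence when $\psi$ solves a nonlinear Dirac equation. This gives $i)$ for $\Omega=0$, with a remainder. Wherever the value of $\psi$ is close to a value taken by the model spinor, it determines a frame of $M$ and a point of the model, and the remainder measures how far this map is from an isometry. The gravitational Hamiltonian is exactly quadratic in the same quantities. We can therefore exchange the static model for a rotating one and absorb the error into the remainder. The perturbation argument takes place in the finite-dimensional space of values of $\psi$, which is why the data need not be close to anything.

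Section \ref{S2} describes the data and the models. Section \ref{S3} contains the divergence identity without rotation, and Section \ref{S4} the correction for rotation. We solve the Dirac equation in Section \ref{S5} and compute the flux at infinity in Section \ref{S6}. Section \ref{S7} constructs a cutoff that removes the correction at the boundary. The main theorem is proved in Section \ref{S8}.

Several ingredients have precedents. M. Herzlich \cite{H} used spinors with a boundary condition at the horizon to obtain a non-sharp Penrose-like inequality. Adding a superpotential to Witten's form is a familiar device in the presence of scalar fields \cite{T}. The identity of Section \ref{S4} is a version, in moving frames, of that of T. Regge and C. Teitelboim \cite{RT}.

\section{The Kerr anti-de Sitter spaces and the admissible data}\label{S2}

Write the hyperbolic metric as $g_{\mathbb H}=V^{-2}d\rho^2+\rho^2g_{S^2}$, where $V=\sqrt{1+\rho^2}$. Points of $S^2\subset\mathbb R^3$ are denoted by $x$, and $\Gamma=x_1\partial_{x_2}-x_2\partial_{x_1}$.

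\begin{definition}
Let $(M,g)$ be a smooth, complete, connected, orientable Riemannian three-manifold with compact (possibly empty) boundary, and let $k$ be a smooth symmetric two-tensor. We say that $(M,g,k)$ is \textit{admissible} if:
\begin{itemize}
\item[$a)$] The complement of a compact set is identified with $\{\rho>\rho_0\}$. There $h=g-g_{\mathbb H}$ with two covariant derivatives, and $k$ with one, have norm $O(\rho^{-\tau})$ for some $\tau>3/2$.
\item[$b)$] $\tr k=0$. The densities $\mu=\frac12(R+6-|k|^2)$ and $j=\dv k$ satisfy $\mu\geq|j|$, and $\rho\mu$ is integrable at infinity.
\item[$c)$] The mean curvature $H=\dv_{\partial M}\nu$ is non-positive, where $\nu$ is the unit normal pointing into $M$.
\end{itemize}
\end{definition}

We may take $\tau\leq2$. Put $\mathbb U(V,h)=V(\dv h-d\tr h)-h(\nabla V,\cdot)+\tr h\,dV$, computed with $g_{\mathbb H}$. The limits
\[
 E=\frac1{16\pi}\lim_{\rho\to\infty}\int_{S_\rho}\mathbb U(V,h)(\nu),\qquad
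 J=-\frac1{8\pi}\lim_{\rho\to\infty}\int_{S_\rho}k(\Gamma,\nu)
\]
over the coordinate spheres exist \cite{CH,CMT}. After a rotation of the chart, $|J|$ is the length of the angular momentum vector. We let $A$ be the infimum of the areas of the boundaries of closed smooth domains in $M$ with bounded complement, the part lying in $\partial M$ being counted. By the coarea formula,
\begin{equation}\label{coarea}
 \int_M|\nabla S|+\int_{\partial M}S\ \geq\ S_\infty A
\end{equation}
for every $S\geq0$ in $W^{1,1}_{loc}$ that equals a constant $S_\infty$ outside a compact set.

The Kerr anti-de Sitter metric with parameters $m>0$ and $|a|<1$ is
\[
 -\frac{\Delta_r}{\Sigma}\Bigl(dt-\frac{a\sin^2\vartheta}{\Xi}d\phi\Bigr)^2+\frac{\Sigma}{\Delta_r}dr^2+\frac{\Sigma}{\Delta_\vartheta}d\vartheta^2
 +\frac{\Delta_\vartheta\sin^2\vartheta}{\Sigma}\Bigl(a\,dt-\frac{r^2+a^2}{\Xi}d\phi\Bigr)^2,
\]
where $\Delta_r=(r^2+a^2)(1+r^2)-2mr$, $\Delta_\vartheta=1-a^2\cos^2\vartheta$, $\Sigma=r^2+a^2\cos^2\vartheta$ and $\Xi=1-a^2$. Let $r_+$ be the largest zero of $\Delta_r$. The \textit{exterior} is the slice $\{t=0,\ r\geq r_+\}$, which is maximal and has totally geodesic boundary. One has \cite{CCK,GPP1,HT}
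\[
 E=\frac m{\Xi^2},\quad J=aE,\quad A=4\pi\frac{r_+^2+a^2}{\Xi},\quad
 \kappa=\frac{\Delta_r'(r_+)}{2(r_+^2+a^2)},\quad \Omega=\frac{a(1+r_+^2)}{r_+^2+a^2},
\]
and these quantities satisfy (\ref{penJ}) with equality. For small $a$ the exterior is foliated by mean convex spheres, so the horizon area is also the least enclosing area. Near $\{a=0,\ r_+>1\}$ we use $(r_0,\Omega)$ as parameters, where $r_0>1$ is defined by $\kappa=(1+3r_0^2)/(2r_0)$. The Killing field that generates the horizon has a lapse $N$ and a shift $Z$ along the exterior, and $\mathcal L_Zg=-2Nk$.

From now on $r_0\in I$. The constants $c,C>0$ depend only on $I$, unless we say otherwise. A function of $(N,x)$, or later of $(N,x,y)$, is $\cO(\lambda)$ if it is bounded by $C\lambda$ together with its derivatives up to order three in $\log N$, $x$ and $y$. Tensors are identified with their components in the frame under consideration, and repeated indices are summed. The connection forms of a frame are $\omega_{ab}=g(\nabla e_a,e_b)$.

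\begin{lemma}\label{gauge}
For small $|\Omega|$ the exterior can be identified with $M_0=[0,+\infty)\times S^2\ni(N,x)$, where $N$ is the lapse, and given an orthonormal coframe $\theta^a$, all depending smoothly on $(r_0,\Omega)$, in such a way that the following holds. Denote by $\varpi_{ab}$ the connection forms and by $k^\Omega$ the second fundamental form. Let $\fu$ be the divergence-free vector field dual to the two-form $\kappa\,x^*(dA_{\partial M_0})$.
\begin{itemize}
\item[$i)$] If $\Omega=0$, then $k^0=0$, $Z=0$, $\fu=\kappa r_0^2r^{-2}x$ and
\[
 \theta^a=x_a\frac{dr}N+r\,dx_a,\qquad \varpi_{ab}=(N-1)(x_adx_b-x_bdx_a),
\]
where $r\geq r_0$ is given by $N^2=1+r^2-(r_0+r_0^3)/r$.
\item[$ii)$] At $N=0$ the forms $\varpi_{ab}$ do not depend on $\Omega$, and $\nabla N-\kappa x$, $\fu-\kappa x$ and $Z$ vanish to second order.
\item[$iii)$] For large $N$, the coframe differs from the one in $i)$ by a matrix $1+\cO(|\Omega|N^{-3})$. Moreover $k^\Omega=\cO(|\Omega|N^{-3})$ and $Z=\Omega\Gamma+\cO(|\Omega|N^{-2})$. In the chart $V=N$ the exterior is admissible, with charges $E_\Omega$ and $J_\Omega$.
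\end{itemize}
\end{lemma}

\begin{proof}
In the coordinate $\sqrt{r-r_+}$ the slice extends across the horizon, smoothly in the parameters, and has a reflection isometry. The lapse is odd, with $|\nabla N|=\kappa$ on the horizon. The shift is even and vanishes on the horizon. Hence $Z$ and $|\nabla N|-\kappa$ vanish there to second order.

For small $\Omega$ the horizon is isometric to a convex surface of revolution in $\mathbb R^3$. Let $x$ be its Gauss map. The embedding identifies each tangent plane with $x^\perp$, and we identify the unit normal with $x$. Since the horizon is totally geodesic, the connection of this frame along it is $-(x_adx_b-x_bdx_a)$. Extend $x$ to be constant on the gradient lines of $N$. Extend the frame by the projected parallel transport along them, which keeps $x_ae_a=\nabla N/|\nabla N|$. These lines have geodesic curvature $O(N^2)$, the field $\fu$ is tangent to them, and $|\fu|$ is even. This gives $ii)$.

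In the coordinates of M. Henneaux and C. Teitelboim \cite{HT}, the space-time metric differs from anti-de Sitter by $\rho^{-3}$ times a tensor whose orthonormal components are smooth in $(1/\rho,x,m,a)$. Thus $N=V(1+O(\rho^{-3}))$. For large $N$ we use their angular coordinate $x$ and orthonormalize the coframe of $i)$. This gives $iii)$, because a change of chart of this order preserves the charges \cite{CH,CMT}. Both constructions reduce to $i)$ when $\Omega=0$. For small $\Omega$ they can therefore be joined by a partition of unity on a compact region.
\end{proof}

\section{A divergence identity for spinors}\label{S3}

Fix a spin structure on $M$. A \textit{spinor} will be a pair of ordinary spinors, so that in a spin frame it is a complex $2\times2$ matrix on which $SU(2)$ acts from the left. With the Pauli matrices $\sigma_a$ and $\sigma_v=v_a\sigma_a$, put
\[
 \langle\phi,\psi\rangle=\tfrac12\re\tr(\phi^*\psi),\qquad
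 \nabla\psi=d\psi-\tfrac14\omega_{ab}\sigma_a\sigma_b\psi,\qquad D=\sigma_a\nabla_a .
\]
Let $\hat\psi$ be the adjoint of the adjugate of $\psi$. The map $\psi\mapsto\hat\psi$ is a parallel, real-linear, isometric involution that anticommutes with each $\sigma_a$. Define
\[
 N=|\psi|^2,\qquad X_a=\langle\sigma_a\psi,\psi\rangle,\qquad \xi=|X|,\qquad n=X/\xi,\qquad w=\det\psi .
\]
Since $\psi\psi^*=N+\sigma_X$, we have $N^2=\xi^2+|w|^2$. The Lichnerowicz formula reads
\begin{equation}\label{lich}
 \dv W=Q(\nabla\psi)+\tfrac14RN,\qquad W_a=\langle\psi,\nabla_a\psi-\sigma_aD\psi\rangle,
\end{equation}
where $Q(p)=|p|^2-|\sigma_ap_a|^2$ for a spinor-valued one-form $p$.

Let $\Phi(\xi,w)$ be a real function, and let $\Phi_w\in\mathbb C$ be its gradient in $w$. Set $q=\Phi_\xi\psi+\Phi_w\sigma_n\hat\psi$ and
\[
 B_v=\tfrac12\sigma_vq\quad(v\perp n),\qquad B_n=\sigma_n\Bigl(\frac\Phi\xi\psi-\frac q2\Bigr),\qquad
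 G=\sigma_aB_a=\frac\Phi\xi\psi+\frac q2,
\]
\[
 \cH[\Phi]=\frac{4\Phi\Phi_\xi}{\xi}-\Phi_\xi^2-|\Phi_w|^2-3 .
\]

\begin{lemma}\label{ident}
Wherever $X\neq0$,
\[
 \dv(2W+2\Phi n)=N\mu+\tfrac12N|k|^2+2Q(\nabla\psi-B)+N\cH[\Phi].
\]
\end{lemma}

\begin{proof}
At a given point take $e_3=n$ and put $\pi_a=\sigma_a\nabla_a\psi$ (no sum). We have $\nabla_aX_b=2\langle\sigma_b\psi,\nabla_a\psi\rangle$ and $\re(\bar\lambda\,dw)=2\langle\lambda\hat\psi,\nabla\psi\rangle$ for $\lambda\in\mathbb C$. So, with $\alpha=\Phi/\xi$,
\[
 Q(\nabla\psi)+\dv(\Phi n)=\sum|\pi_a|^2-\Bigl|\sum\pi_a\Bigr|^2+2\langle\alpha\psi,\pi_1+\pi_2\rangle+2\langle q,\pi_3\rangle .
\]
This quadratic polynomial is critical at $\pi_1=\pi_2=q/2$, $\pi_3=\alpha\psi-q/2$, that is, at $\nabla\psi=B$. The critical value is $2\alpha\langle\psi,q\rangle-|q|^2/2$. Since $\hat\psi\psi^*=\bar w$, the spinors $\psi$ and $\lambda\sigma_n\hat\psi$ are orthogonal, so this value is $\frac12N(\cH+3)$. Now use (\ref{lich}) and $R=2\mu+|k|^2-6$.
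\end{proof}

We next choose $\Phi$. Let $c_0=(r_0^3-r_0)/2$, which is positive because $r_0>1$. Define $\varrho=\varrho(\xi,w)\geq(2c_0)^{1/3}$ and $\Phi_0$ by
\[
 \varrho^2-\frac{2c_0}\varrho=\xi^2+|w-1|^2,\qquad \Phi_0=\varrho-\frac{c_0}{2\varrho^2}.
\]
Both are smooth positive functions comparable to $1+N$. The gradient of $\Phi_0$ is $(\xi,w-1)/\varrho$, and substitution gives $\cH[\Phi_0]=0$. At $\psi=0$ we have $\varrho=r_0$ and $2\Phi_0=\kappa$. With $r=r(N)$ as in Lemma \ref{gauge}, put
\[
 f=1-\frac{r_0}{r},\qquad \ell=\frac{N^2}{1+N},\qquad y=\frac{w-f}{\ell},\qquad z=w-1+\frac{r_0}\varrho .
\]
Since $N^2=f\,(1+r^2+rr_0+r_0^2)$, we have $f\leq N/2$, and $f$ is comparable to $\min\{N^2,1\}$. If $y=0$, then $\varrho=r$ and $z=0$. For fixed $N$, the function $\varrho$ depends only on $\re w$ and is decreasing in it. Hence
\begin{equation}\label{zy}
 |z|\geq\ell|y| .
\end{equation}

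To make the inequality $\cH\geq0$ strict away from $y=0$, take a non-increasing cutoff $\chi_0(N)$ equal to $1$ for $N\leq1/2$ and to $0$ for $N\geq1$, and set
\[
 \Phi_1=\Phi_0+\Psi,\qquad \Psi=-\epsilon u|z|^2,\qquad u=\frac1\varrho+\frac{\chi_0(N)}{N^2}.
\]

\begin{proposition}\label{phi}
If $\epsilon>0$ is small, then $\Phi_1>0$ and:
\begin{itemize}
\item[$a)$] $\cH[\Phi_1]\geq c|y|^2$, and $\cH[\Phi_1]=0$ where $y=0$;
\item[$b)$] $2\Phi_1\geq\kappa+c\ell$ where $w=0$;
\item[$c)$] $2N\Phi_1/\xi\geq\kappa-CN$ where $N\leq1$.
\end{itemize}
\end{proposition}

\begin{proof}
Here $\partial$ is the gradient in $(\xi,w)$. From the definitions, $u$ is comparable to $1/\ell$ and
\[
 |z|\leq CN,\quad|\partial z|\leq C,\quad\frac{|z_\xi|}\xi\leq \frac C{\varrho^3},\quad|\partial u|\leq\frac C{N\ell},\quad\frac{|u_\xi|}\xi\leq\frac C{N^2\ell}.
\]
It follows that
\begin{equation}\label{Psi}
 |\Psi|\leq C\epsilon|z|^2/\ell,\qquad|\partial\Psi|\leq C\epsilon|z|/\ell,\qquad|\Psi_\xi|/\xi\leq C\epsilon/\ell .
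\end{equation}
In particular $\Phi_1\geq\Phi_0/2$. Let $K=4\Phi_0\xi^{-1}\partial_\xi-2\,\partial\Phi_0\cdot\partial$. Then
\[
 \cH[\Phi_1]=K\Psi+\frac{4\Psi}\varrho+\frac{4\Psi\Psi_\xi}\xi-|\partial\Psi|^2 .
\]
One computes $K\varrho=2$ and $Kz=-2z/\varrho$, so the first two terms add up to $-\epsilon|z|^2Ku$. Also
\[
 KN^2=4(\varrho+c_0\varrho^{-2})+4(1-\re w)/\varrho,
\]
which is at least $c$ for $N\leq1$. Therefore $-Ku\geq c\ell^{-2}$. By (\ref{Psi}) the last two terms are at most $C\epsilon^2|z|^2\ell^{-2}$ in absolute value. Together with (\ref{zy}) this gives $a)$.

If $w=0$, then $\xi^2+|w-1|^2=N^2+1$. So $2\Phi_0\geq\kappa+c\ell$ and $|z|\leq C\min\{N^2,1\}$, which gives $|\Psi|\leq C\epsilon\ell$ and $b)$.

For $N\leq1$ we have $|z|\leq C(|w|+N^2)$, hence $2\Phi_1\geq\kappa-CN-C\epsilon|w|^2/N^2$. Since $\xi/N\leq1-|w|^2/(2N^2)$, we obtain $c)$.
\end{proof}

From now on $B$ refers to $\Phi_1$, unless stated otherwise. On $M_0$ consider the spinor given in the coframe $\theta^a$ by
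\[
 \psi_*=s_0+s_2\sigma_x,\qquad s_0^2+s_2^2=N,\quad s_0^2-s_2^2=f,\quad s_0,s_2\geq0 .
\]
It has $|\psi_*|^2=N$, $n=x$ and $y=0$.

\begin{lemma}\label{model}
If $\Omega=0$, then $\nabla\psi_*=B(\psi_*)$.
\end{lemma}

\begin{proof}
On $y=0$ the functions $\Phi_1$ and $\Phi_0$ agree to first order. Using $\xi=2s_0s_2$ and $\hat\psi_*=s_0-s_2\sigma_x$, we get
\[
 q=\frac\xi r\psi_*+\frac{f-1}r\sigma_x\hat\psi_*=\frac{(N+1)s_2+(N-1)s_0\sigma_x}{r}.
\]
By Lemma \ref{gauge} $i)$, this equals $2\sigma_v\nabla_v\psi_*$ for every unit vector $v\perp x$. In the radial direction both $\nabla_n\psi_*$ and $B_n$ are real combinations of $1$ and $\sigma_x$, so it suffices to compare the derivatives of $N$ and $w$ that they induce. For $B_n$ these are
\[
 2\Phi_0-\frac{N^2-f}r=r+\frac{r_0+r_0^3}{2r^2}\qquad\text{and}\qquad\frac{N(1-f)}r,
\]
which equal $N\,dN/dr$ and $N\,df/dr$.
\end{proof}

To solve the equation $D\psi=G$ we shall have to truncate $\Phi_1$. Put
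\[
 h_1=\Phi_1/\xi\in(0,+\infty],\qquad h_2=1+\eta+C_0/N,\qquad\Phi_2=\xi h_2 .
\]
Let $G_1,G_2$ be the spinors $G$ associated with $\Phi_1,\Phi_2$. For $\Phi_2$ one has $q=h_2\psi-C_0N^{-2}\sigma_X\psi$, and Lemma \ref{ident} remains valid across $X=0$. Define the \textit{tube}
\[
 \cT=\{\psi\neq0:\ |y|\leq y_0\},
\]
and write $t=|w-1|/N$.

\begin{lemma}\label{trunc}
The positive constants $\epsilon$, $\eta$, $C_0\geq\kappa$, $y_0$ and $N_1$ can be chosen so that:
\begin{itemize}
\item[$a)$] $\cH[\Phi_2]\geq c$.
\item[$b)$] On $\cT$ we have $|w|\leq\frac34N$ and $h_1<h_2$, and $w\neq0$ if $N\leq2$.
\item[$c)$] If $N\geq N_1$ and $h_i=\min\{h_1,h_2\}$, then
\[
 |G_i-\tfrac32\psi|\leq\min\{\tfrac35t,\tfrac1{10}\}|\psi|+CN^{-3/2}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Since $\xi\leq N$, we have $\cH[\Phi_2]+3=3h_2^2+2h_2h_2'\xi^2/N-\xi^2h_2'^2\geq3(1+\eta)^2$. This is $a)$.

For large $N$, both $\varrho$ and $\Phi_0$ equal $(\xi^2+t^2N^2)^{1/2}(1+O(N^{-3}))$, and $|z|\leq tN+C/N$. With (\ref{Psi}) and small $\epsilon$ this gives $h_1\geq1+t^2/4-CN^{-3}$. If $t\leq1/2$, it also gives
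\begin{equation}\label{far}
\begin{gathered}
 |h_1-1|\leq C(t^2+N^{-3}),\\
 |q-\psi|\leq(1+C\epsilon+Ct+C/N)\,t|\psi|+CN^{-3/2},
\end{gathered}
\end{equation}
where $q$ refers to $\Phi_1$. In particular $h_1\leq1+Cy_0^2+C/N$ on all of $\cT$, if $y_0\leq1/4$. Given $\eta$, we obtain $b)$ by taking $C_0$ large and $y_0$ small.

Take $N_1\geq C_0/\eta$ large, and let $N\geq N_1$. If $h_1\leq h_2$, then $t\leq3\sqrt\eta$, and $c)$ follows from (\ref{far}) for small $\epsilon$ and $\eta$. If $h_2\leq h_1$, then $t\geq c\sqrt\eta$ while $|G_2-\frac32\psi|\leq4\eta|\psi|$, and $c)$ follows again for small $\eta$.
\end{proof}

These constants are now fixed.

\section{Correction for the rotation}\label{S4}

In this section we work on the part of $M$ where a spinor $\psi$ takes values in $\cT$. The matrix $\psi+\hat\psi$ is a real multiple of an element of $SU(2)$, and $|\psi+\hat\psi|^2=2(N+\re w)>0$. So there is a unique spin frame $e_a$ in which it is a positive multiple of the identity. In this \textit{adapted frame},
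\[
 \psi=s_0+is_1+s_2\sigma_x,\qquad s_0,s_2>0,\quad s_1\in\mathbb R,\quad x=n\in S^2 ,
\]
and this matrix is a function of $(N,x,y)$. We obtain a map $F=(N,x)$ to $M_0$, and we regard the quantities of Lemma \ref{gauge} as functions of $F$. Giving $\nabla\psi$ is the same as giving $\omega$, $dF$ and $dy$. Put
\[
 \ba=(\nabla\psi-B)/|\psi| .
\]

\begin{lemma}\label{jets}
The components of $\omega$, $dx$, $\frac\ell N\,d\log N=\frac{dN}{1+N}$ and $\frac\ell N\,dy$ are affine functions of $\ba$ with coefficients $\cO(1)$.
\end{lemma}

\begin{proof}
The frame, $x$ and $w/N$ are coordinates for $\psi/|\psi|$ on a compact part of the unit sphere. On $\cT$ we have $w=\cO(\ell)$, $z=\cO(\ell)$, $h_1=\cO(N/\ell)$ and $q=\cO(|\psi|)$. Also $\sigma_n\psi-\psi=\cO(\ell/N)|\psi|$, because this difference, divided by $|\psi|$, is smooth in $w/N$ and vanishes at $w=0$. Hence
\[
 B=h_1\,n\otimes\psi+\cO(|\psi|).
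\]
The first term only rescales $\psi$. It contributes to $d\log N$ and not to $\omega$, $dx$ or $d(w/N)$. Finally, $dy=\frac N\ell\,d(w/N)+\cO(1)\,d\log N$.
\end{proof}

Let $\ba_\Omega(F)$ be the value of $\ba$ for the spinor $\psi_*$ on the rotating model. Lemmas \ref{gauge} and \ref{model} give $\ba_\Omega=\cO(|\Omega|(1+N)^{-3})$; near $N=0$ this uses that $\nabla N-\kappa x$ vanishes to second order. We measure the deviation from the rotating model by
\[
 \bd=(\ba-\ba_\Omega,\ k-k^\Omega,\ y).
\]
When $\bd=0$ we have $\omega=\varpi$, $dy=0$ and $\theta^a(dF\,e_b)=\delta_{ab}$.

On $M_0$ define the vector field $U=\fu-\nabla N-k^\Omega Z$ and the one-forms
\[
 \lambda_{ac}=N\varpi_{ac}+U_a\theta^c-U_c\theta^a+(Z_ak^\Omega_{bc}-Z_ck^\Omega_{ba})\theta^b .
\]
Given any orthonormal frame $e_a$ on $M$ and any map $F$ to $M_0$, put $\gamma_a=\dv e_a$ and
\[
 \Theta^\Omega_a=-N\gamma_a+F^*\lambda_{ac}(e_c)+\fu_a-2U_a+k_{ab}Z_b .
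\]
On the model itself $\Theta^\Omega=\fu$.

\begin{lemma}\label{RT}
The expression $\dv\Theta^\Omega-N\mu-Z\cdot j$ is a polynomial of degree at most two in the components of $\omega$, $dF$ and $k$, with coefficients depending on $F$. It vanishes together with its first derivatives at $(\varpi,\mathrm{id},k^\Omega)$.
\end{lemma}

\begin{proof}
We have $R=-2\dv(\gamma_ae_a)+\gamma_a\gamma_a-\omega_{ab}(e_c)\,\omega_{ac}(e_b)$. Since $\lambda_{ac}=-\lambda_{ca}$, the field $F^*\lambda_{ac}(e_c)e_a$ is dual to a sum of two-forms of the type $F^*\lambda_{ac}\wedge e^b$, and its divergence contains no second derivatives of $F$. This proves the first assertion.

On the model the expression equals $\dv\fu=0$. Keep $F=\mathrm{id}$ on $M_0$, vary the frame by $\dot e_c=P_{bc}e_b$, and vary the components of $k$ by a trace-free $\dot k$. At a given point this realizes an arbitrary variation of $(\omega,dF,k)$. The metric varies by $h=-(P+P^T)$, and $\gamma_a-\varpi_{ac}(e_c)$ varies by $\nabla_bP_{ba}-\nabla_a\tr P$. The variation of the vector density $\Theta^\Omega dv$, divided by $dv$, is therefore
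\begin{multline*}
 -N(\nabla_bP_{ba}-\nabla_a\tr P)+(P_{ac}-\delta_{ac}\tr P)(\nabla N+k^\Omega Z)_c\\
 +\langle k^\Omega,P\rangle Z_a+\bigl((\dot k-k^\Omega P)Z\bigr)_a .
\end{multline*}
Let $P'$ be the antisymmetric part of $P$, and let $k'=\dot k+Pk^\Omega-k^\Omega P$ be the variation of $k$ as an endomorphism. The last display is the sum of the divergence-free field $-\nabla_b(NP'_{ba})$ and
\[
 \tfrac12\mathbb U(N,h)+k'Z+\tfrac12(\tr h)\,k^\Omega Z-\tfrac12\langle k^\Omega,h\rangle Z ,
\]
with $\mathbb U$ computed in the model metric. This is the boundary integrand of \cite{RT}. Because $N$ and $Z$ are the lapse and shift of a Killing field of a vacuum space-time, its divergence is the variation of $N\mu+Z\cdot j$.
\end{proof}

\begin{lemma}\label{same}
If $y\equiv0$, then $2W+2\Phi_1n=\Theta^0$ in the adapted frame.
\end{lemma}

\begin{proof}
Inserting $\psi=s_0+s_2\sigma_x$ in $W_a=-\sum_{c\neq a}\langle\psi,\sigma_a\sigma_c\nabla_c\psi\rangle$ gives
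\[
 2W_a=-N\gamma_a-2s_2^2\,(x_adx_c-x_cdx_a)(e_c),\qquad 2s_2^2=N-f .
\]
For $\Omega=0$ we have $U=(r_0^3r^{-2}-r)x$. Hence $\lambda_{ac}=(f-N)(x_adx_c-x_cdx_a)$ and $\fu-2U=2\Phi_0x$.
\end{proof}

Let $\partial_y\psi$ be the derivative at $y=0$ of the matrix $\psi(N,x,y)$. It is $\cO(\ell/|\psi|)$. Denoting the bilinear form of $Q$ by the same letter, set
\[
 \Pi_c(y)=4Q\bigl(|\psi|\ba_\Omega,\ e^c\otimes\partial_y\psi[y]\bigr).
\]
Fix a cutoff $\chi(y)$, equal to $1$ near $0$ and supported in $|y|\leq y_0/2$. Our correction is the vector field
\[
 \Delta=\chi(y)\bigl(\Theta^\Omega-\Theta^0-\Pi(y)\bigr),
\]
extended by zero where $\psi\notin\cT$. The terms $-N\gamma_a$ cancel, so that
\begin{equation}\label{Delta}
 \Delta_a=\lambda'_{ac}(e_c)+Y'_a+k_{ab}Z'_b,\qquad Z'=\chi(y)Z ,
\end{equation}
where $\lambda'_{ac}=-\lambda'_{ca}$ is a combination of $dx$ and $dN/(1+N)$. By Lemma \ref{gauge}, the coefficients of $\lambda'$, $Y'$ and $Z'$ are all $\cO(|\Omega|\ell)$. Near $N=0$ this follows from part $ii)$ of that lemma, which makes $U$, $Z$ and $N(\varpi-\varpi|_{\Omega=0})$ vanish to second order. For large $N$, part $iii)$ gives more: the coefficients of $\lambda'$ are $\cO(N^{-1})$ and $Y'=\cO(N^{-2})$.

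Let $\bar\Delta$ be $\chi(y)$ times the value that $\Delta$ takes, for the same $F$, when $\bd=0$. It depends only on $\psi$. Put $\Delta'=\Delta-\bar\Delta$.

\begin{proposition}\label{rot}
For small $|\Omega|$, wherever $\psi\in\cT$,
\begin{multline}\label{rotineq}
 \dv(2W+2\Phi_1n+\Delta)\geq N\mu+Z'\cdot j\\
 +N\Bigl(2Q(\ba-\ba_\Omega)+\tfrac12|k-k^\Omega|^2+c|y|^2-C|\Omega||\bd|^2\Bigr).
\end{multline}
Moreover $|\bar\Delta|\leq C|\Omega|\ell$, $|\Delta'|\leq C|\Omega|\ell|\bd|$, and
\[
 |\dv\bar\Delta|\leq C|\Omega|N(1+|\bd|),\qquad|\dv\Delta'-Z'\cdot j|\leq C|\Omega|N(|\bd|+|\bd|^2).
\]
\end{proposition}

\begin{proof}
By (\ref{Delta}), each term of $\dv\Delta-Z'\cdot j$ is a product of three factors. The first is a coefficient $\cO(|\Omega|\ell)$. The second is one of $\omega$, $dx$, $d\log N$, $dy$, and the third is one of $1$, $dx$, $dN/(1+N)$, $k$. Lemma \ref{jets} then shows that
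\[
 \dv\Delta=Z'\cdot j+N\mathcal P ,
\]
where $\mathcal P$ is a polynomial of degree at most two in $(\ba,k)$ with coefficients $\cO(|\Omega|)$. The same argument applies to $\bar\Delta$ and $\Delta'$. The field $\Delta'$ vanishes identically on the rotating model, so its polynomial vanishes at $\bd=0$. This proves the last four estimates.

By Lemma \ref{ident}, the left-hand side of (\ref{rotineq}) equals $N\mu+Z'\cdot j+N\mathcal L$, with
\[
 \mathcal L=2Q(\ba)+\tfrac12|k|^2+\mathcal P+\cH[\Phi_1].
\]
We claim that, for fixed $F$, both $\mathcal L$ and its differential vanish at $\bd=0$. Use the variables $(\omega,dF,k,dy,y)$. For the value and the derivatives in $(\omega,dF,k)$ we may assume $y\equiv0$. Then the vector field is $\Theta^\Omega$ by Lemma \ref{same}, and Lemma \ref{RT} applies.

The difference $\Theta^\Omega-\Theta^0$ does not involve $y$. So the only terms of $N\mathcal L$ that are linear in $dy$ at $\bd=0$ come from $2Q(\nabla\psi-B)$ and from $-\dv\Pi(y)$. They cancel by the definition of $\Pi$.

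Finally, on the rotating model keep the frame and $F=\mathrm{id}$, and vary $y$ with compact support. There $N\mathcal L$ is a divergence, so the first variation of its integral is zero. As the derivative in $dy$ vanishes, so does the derivative in $y$. The claim is proved.

By Proposition \ref{phi}, $\cH[\Phi_1]$ vanishes to second order at $y=0$. Hence $\mathcal L-\cH[\Phi_1]$ vanishes to second order at $\bd=0$, and Taylor's formula gives
\[
 \bigl|\mathcal L-\cH[\Phi_1]-2Q(\ba-\ba_\Omega)-\tfrac12|k-k^\Omega|^2\bigr|\leq C|\Omega||\bd|^2 .
\]
Since $\cH[\Phi_1]\geq c|y|^2$, this proves (\ref{rotineq}).
\end{proof}

\section{The nonlinear Dirac equation}\label{S5}

Fix an admissible data set. In this section and the next, constants may depend on it and on the parameters $\delta\in(0,1/4)$ and $\beta$ introduced below.

The function $\Phi_1n$ is singular where $X=0$, and we regularize it. For large $\beta$ put
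\[
 h_3=\beta,\qquad \Phi_3=\beta\xi,\qquad Y=\min\{h_1,h_2,h_3\}\,X .
\]
We say that $h_i$ is \textit{active} where it attains the minimum. By Proposition \ref{phi} $c)$, if $\beta$ is large in terms of $\delta$, then only $h_3$ is active where $2\beta N\leq(1-\delta)\kappa$. Since $h_1$ is not active near $X=0$, the vector $Y$ is a locally Lipschitz function of $\psi$.

Let $\chi_\beta(N)$ be a cutoff equal to $0$ for $2\beta N\leq(1-2\delta)\kappa$ and to $1$ for $2\beta N\geq(1-\delta)\kappa$, with $|\chi_\beta'|\leq C\beta/\delta$. Define
\[
 \tilde G_1=G_1+\chi(y)|\psi|\,\sigma_c(\ba_\Omega)_c,\qquad\tilde G_2=G_2,\qquad\tilde G_3=(1+\tfrac12\chi_\beta)\beta\psi .
\]
Let $\mathcal G(\psi)$ be the convex hull of those $\tilde G_i(\psi)$ for which $h_i$ is active. This set-valued map is upper semicontinuous and locally bounded.

On the end, take the frame dual to $x_a\,d\rho/V+\rho\,dx_a$ and orthonormalize it symmetrically with respect to $g$. In that frame put
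\[
 \psi_\infty=s_0+s_2\sigma_x,\qquad s_0^2+s_2^2=V,\qquad s_0^2-s_2^2=1 ,
\]
and cut $\psi_\infty$ off so that it is supported in the end. The calculation of Lemma \ref{model} with $r_0=0$ shows that it is a Killing spinor when $g=g_{\mathbb H}$. Hence
\begin{equation}\label{killing}
 \nabla_a\psi_\infty-\tfrac12\sigma_a\psi_\infty=O(\rho^{1/2-\tau})\in L^2 .
\end{equation}

\begin{proposition}\label{exist}
There is a spinor $\psi=\psi_\infty+\varphi$, with $\varphi\in H^1(M)$, such that
\[
 D\psi\in\mathcal G(\psi)\ \text{ almost everywhere},\qquad\sigma_\nu\psi=\psi\ \text{ on }\partial M .
\]
It belongs to $W^{1,p}_{loc}$ up to the boundary for all $p<\infty$, and $\varphi\to0$ at infinity.
\end{proposition}

\begin{proof}
Let $L=D-\frac32$. We have $2\langle D\varphi,\varphi\rangle=\dv X(\varphi)$. If $\sigma_\nu\varphi=\varphi$ on $\partial M$, then $X(\varphi)\cdot\nu\geq0$ there, so $\int\langle L\varphi,\varphi\rangle\leq-\frac32\int|\varphi|^2$. Thus
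\begin{equation}\label{Linv}
 \|\varphi\|_{L^2}\leq\tfrac23\|L\varphi\|_{L^2}.
\end{equation}
The adjoint problem, with operator $-D-\frac32$ and boundary condition $\sigma_\nu\varphi=-\varphi$, satisfies the same estimate. These local boundary conditions are elliptic \cite{BC}, and the curvature is bounded. So $L$ is an isomorphism from $\{\varphi\in H^1:\sigma_\nu\varphi=\varphi\}$ onto $L^2$.

We claim that there is a bounded function $\mathfrak e\in L^2$, tending to zero at infinity, such that for every $\varphi$ and every $G\in\mathcal G(\psi_\infty+\varphi)$,
\begin{equation}\label{growth}
 |G-\tfrac32(\psi_\infty+\varphi)-L\psi_\infty|\leq1.3\,|\varphi|+\mathfrak e .
\end{equation}
Write $\psi=\psi_\infty+\varphi$. For $N\geq N_1$, $h_3$ is not active and Lemma \ref{trunc} $c)$ applies, since $\tilde G_1-G_1=O(N^{-5/2})$. Therefore $|G-\frac32\psi|\leq\frac1{10}|\psi|+C$ for all values of $\psi$. This proves (\ref{growth}) on compact sets. It also proves it far out when $|\varphi|\geq\frac1{10}|\psi|$, because then $|\varphi|\geq\frac1{11}|\psi_\infty|$ is large. Suppose instead that $|\varphi|\leq\frac1{10}|\psi|$. Since $w(\psi_\infty)=1$,
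\[
 |w-1|\leq|\varphi||\psi+\psi_\infty|\leq2.1\,|\varphi||\psi| ,
\]
and Lemma \ref{trunc} $c)$ gives $|G-\frac32\psi|\leq1.26\,|\varphi|+C\rho^{-3/2}$. With (\ref{killing}), the claim follows.

For $\zeta\in L^2$ put $\psi=\psi_\infty+L^{-1}\zeta$, and consider the set of measurable selections of $\mathcal G(\psi)-\frac32\psi-L\psi_\infty$. This set is non-empty and convex. Since $1.3\cdot\frac23<1$, (\ref{Linv}) and (\ref{growth}) show that the resulting set-valued map preserves a large closed ball of $L^2$. Its graph is weakly closed. Indeed, weak convergence of $\zeta$ gives almost everywhere convergence of $\psi$ along a subsequence, and one concludes by upper semicontinuity and Mazur's lemma. The Kakutani--Fan--Glicksberg theorem \cite{G} provides a fixed point, which is the desired solution. The remaining assertions follow from $|D\varphi|\leq C|\varphi|+\mathfrak e$ and the local elliptic estimates.
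\end{proof}

From now on $\psi$ is this solution. By approximation, the divergence identities above hold for it in the sense of distributions, with the boundary terms computed below. Far out, $\psi$ lies in $\cT$ and only $h_1$ is active. There $t|\psi|\leq C|\varphi|$, so (\ref{far}) and (\ref{killing}) give
\begin{equation}\label{dL2}
 |\psi||\bd|\leq C(|\varphi|+|\nabla\varphi|+\rho^{1/2-\tau})\in L^2 .
\end{equation}

\section{Limit of the flux}\label{S6}

Let $\chi_1$ be a cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. The \textit{flux at infinity} of a vector field $\Theta$ is the limit of $-\int\Theta\cdot\nabla(\chi_1(\rho/\rho_1))$ as $\rho_1\to\infty$. It is zero if $\Theta$ is integrable, and also if $\Theta$ is the divergence of a two-form.

\begin{proposition}\label{flux}
The flux at infinity of $2W+2Y+\Delta$ is
\[
 \mathcal F=8\pi(E-\Omega J)-8\pi(E_\Omega-\Omega J_\Omega)+\kappa A_\Omega .
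\]
\end{proposition}

\begin{proof}
We first replace $\psi$ by $\psi_\infty$. The field $W+X$ is the quadratic form of
\[
 \mathcal B_a(\phi,\psi)=\langle\phi,\nabla_a\psi-\sigma_aD\psi+\sigma_a\psi\rangle .
\]
The antisymmetric part of $\mathcal B$ is the divergence of a two-form. The field $\mathcal B(\varphi,\varphi)$ is integrable, and so is $\mathcal B(\varphi,\psi_\infty)$ by (\ref{killing}). By (\ref{far}), the derivative of $Y-X$ with respect to $\psi$ is $O(|\varphi|+\rho^{-3/2})$ on the segment from $\psi_\infty$ to $\psi$. So $Y-X$ changes by an integrable field. By (\ref{Delta}) and the bounds that follow it, $\Delta$ changes by $O(\rho^{1/2-\tau})(|\varphi|+|\nabla\varphi|)$, which is integrable too.

Now consider $\psi_\infty$. The flux of $2W+2X$ through $S_\rho$ tends to $8\pi E$. This is the usual computation \cite{CH}; it is also the case $r_0=0$, $\fu=0$ of the proofs of Lemmas \ref{RT} and \ref{same}, with quadratic errors $O(\rho^{1-2\tau})$. By Lemma \ref{gauge} $iii)$, the flux of the term $k_{ab}Z'_b$ tends to $-8\pi\Omega J$. The field $2(Y-X)$ and the other two terms of (\ref{Delta}) are $O(\rho^{-2})$, and they differ from their values for $g=g_{\mathbb H}$ by $O(\rho^{-2-\tau})$. Hence the flux through $S_\rho$ is
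\[
 8\pi(E-\Omega J)+\mathfrak c(\rho)+o(1),
\]
where $\mathfrak c$ does not depend on the data.

To find the contribution of $\mathfrak c$, apply the same argument to the rotating model and the spinor $\psi_*$. This is allowed, because $\psi_*-\psi_\infty$ and its derivative are $O(\rho^{-3/2})$. In that case the vector field is $\Theta^\Omega=\fu$, whose flux is $\kappa A_\Omega$.
\end{proof}

\section{A cutoff near the boundary}\label{S7}

On $\partial M$ the boundary condition gives $w=0$ and $X=N\nu$. By Lemma \ref{trunc} $b)$, $\Delta$ vanishes near the points of $\partial M$ where $N\leq2$. Where $N$ is large, $\psi$ may lie in $\cT$, and then $\Delta'\cdot\nu$ contains $k$ and derivatives of $\psi$ that we do not control. We now construct a spinor that will serve to cut $\Delta'$ off.

The constants $c,C$ again depend only on $I$. Put
\begin{gather*}
 T=\{p\in M:\ \psi(p)\in\cT,\ 2\beta N>(1-2\delta)\kappa\},\\
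 \cR=\int_TN|\bd|^2+\int_MN\mu+\int_{\partial M}|H|N+\int_{\partial M\cap\{N\geq1\}}N .
\end{gather*}
This number is finite, by (\ref{dL2}) and the integrability of $\rho\mu$.

Recall that the operator $\mathcal D=\frac H2-\sum_{a=1}^2\sigma_\nu\sigma_a\nabla_a$ on $\partial M$, where $e_1,e_2$ are tangent to $\partial M$, is self-adjoint and anticommutes with $\sigma_\nu$. For every spinor $\phi$,
\begin{equation}\label{bdry}
 \nabla_\nu\phi-\sigma_\nu D\phi=\mathcal D\phi-\tfrac H2\phi .
\end{equation}

\begin{proposition}\label{cut}
There is a continuous spinor $\phi$ such that
\[
 \int_M|\phi|^2+|\nabla\phi|^2\leq C\cR ,
\]
and such that $|\phi|\geq|\psi|$ at the points of $\partial M$ where $\psi\neq0$ and $y\in\operatorname{supp}\chi$.
\end{proposition}

\begin{proof}
Let $\zeta=\chi_2(N,y)\psi$, where the cutoff $\chi_2=\cO(1)$ is supported in $\{N\geq1,\ |y|\leq y_0\}$ and equals $1$ on $\{N\geq2,\ |y|\leq y_0/2\}$. On $\partial M$ we have $\sigma_\nu\hat\zeta=-\hat\zeta$. Write $\phi_\pm=\frac12(1\pm\sigma_\nu)\phi$, and solve
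\[
 L\phi=0,\qquad\phi_-=\hat\zeta\ \text{ on }\partial M,\qquad\phi\in H^1 .
\]
This is possible by the first paragraph of the proof of Proposition \ref{exist}. The solution is in $W^{1,p}_{loc}$, and $|\phi|\geq|\zeta|$ on $\partial M$. It remains to prove the estimate.

Integrating $\dv X(\phi)=3|\phi|^2$ gives
\begin{equation}\label{phiL2}
 3\int_M|\phi|^2+\int_{\partial M}|\phi_+|^2=\int_{\partial M}|\zeta|^2\leq\cR .
\end{equation}
Let
\[
 \mathcal I=\int_M\Bigl(|\nabla\phi|^2+\frac{R+7}4|\phi|^2\Bigr)+\frac12\int_{\partial M}|H||\phi|^2 .
\]
Since $\mathcal D$ commutes with $\phi\mapsto\hat\phi$, formulas (\ref{lich}) and (\ref{bdry}) give
\[
 \mathcal I=4\int_M|\phi|^2-2\int_{\partial M}\langle\hat\phi,\mathcal D\zeta\rangle .
\]

To estimate the last term, put $\cV_a=\nabla_a\zeta-\sigma_aD\zeta$. Then $\nabla_a\cV_a=\frac R4\zeta$, and $\mathcal D\zeta=\cV_\nu+\frac H2\zeta$ on $\partial M$. Write $\cV=\bar\cV+\cV'$, where $\bar\cV$ is obtained from $\cV$ by replacing $\nabla\psi$ with $B+|\psi|\ba_\Omega$. Thus $\bar\cV=\cO(|\psi|)$ depends only on $\psi$, and $|\cV'|\leq C|\psi||\bd|$. Both are supported in $T\cap\{N\geq1\}$.

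By Lemma \ref{jets}, $\nabla_a\bar\cV_a$ is affine in $\ba$ with coefficients $\cO(|\psi|)$. The expression
\[
 \nabla_a\cV'_a=\tfrac14(2\mu+|k|^2-6)\zeta-\nabla_a\bar\cV_a
\]
vanishes when $\mu=0$ and $\bd=0$, because $\cV'\equiv0$ on the rotating model. Therefore
\[
 |\nabla_a\cV'_a|\leq C|\psi|\bigl(\mu+|k-k^\Omega|^2+|\bd|\bigr).
\]
Also $\mu+|k-k^\Omega|^2\leq C(R+7)$. The divergence theorem and the Cauchy--Schwarz inequality now give
\[
 \Bigl|\int_{\partial M}\langle\hat\phi,\cV'_\nu\rangle\Bigr|\leq\int_M|\nabla\phi||\cV'|+|\phi||\nabla_a\cV'_a|\leq C\sqrt{\cR\,\mathcal I}.
\]
The term $\frac H2\zeta$ contributes at most $C\sqrt{\cR\,\mathcal I}$ as well, and $\bar\cV_\nu$ contributes at most $C\cR$ by (\ref{phiL2}). Hence $\mathcal I\leq C\cR+C\sqrt{\cR\,\mathcal I}$, and so $\mathcal I\leq C\cR$.
\end{proof}

\section{The Penrose inequality with angular momentum}\label{S8}

On $T$ put $v=\min\{1,2|\phi|/|\psi|\}$, and define on $M$
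\[
 \Theta=2W+2Y+\chi_\beta(\Delta-v\Delta'),\qquad S=\min\{2\beta N,(1-2\delta)\kappa\}.
\]
Near $\partial M$ we have $\Theta=2W+2Y+\chi_\beta\bar\Delta$, by Proposition \ref{cut}. The field $v\Delta'$ is bounded by $C|\phi||\psi||\bd|$, which is integrable at infinity. So the flux of $\Theta$ at infinity is $\mathcal F$.

Write $D\psi=\sum t_i\tilde G_i$ as a convex combination over the active indices, and let $B^t=\sum t_iB[\Phi_i]$. Define a function $\cE\geq0$ as follows. On $T$, let $\cE=N|\bd|^2$. At the points outside $T$ where $h_3$ is not active, let $\cE=|\nabla\psi-B^t|^2+N$. Elsewhere let $\cE=0$.

\begin{lemma}\label{pointwise}
If $|\Omega|$ is small in terms of $I$, and $\beta$ is large in terms of $I$ and $\delta$, then almost everywhere
\[
 \dv\Theta\geq\tfrac12N\mu+c\,\cE+(1-2\beta^{-2})|\nabla S|-C|\Omega|(|\phi|^2+|\nabla\phi|^2).
\]
\end{lemma}

\begin{proof}
We begin with three observations. First, $|Z'|\leq N/2$, so the term $\chi_\beta(1-v)Z'\cdot j$ in $\dv\Theta$ is at least $-N\mu/2$.

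Second, on $T$ we have $Nv^2\leq4|\phi|^2$ and $|\psi||\nabla v|\leq2|\nabla\phi|+v|\nabla\psi|$. Lemma \ref{jets} gives $\ell|\nabla\psi|/|\psi|\leq CN(1+|\bd|)$. So Proposition \ref{rot} yields
\begin{equation}\label{verr}
 v\,|\dv\Delta'-Z'\cdot j|+|\nabla v||\Delta'|\leq C|\Omega|\bigl(N|\bd|^2+|\phi|^2+|\nabla\phi|^2\bigr).
\end{equation}

Third, where several $h_i$ are active, their gradients along $M$ agree almost everywhere. So $\dv Y$ may be computed from any active index, or from any convex combination of them. In particular, where $h_3$ is active, Lemma \ref{ident} gives
\begin{multline}\label{cone}
 \dv(2W+2Y)=N\mu+\tfrac12N|k|^2+2|\mathring\nabla\psi|^2\\
 -\tfrac43|D\psi-\tfrac32\beta\psi|^2+3(\beta^2-1)N ,
\end{multline}
with $\mathring\nabla_a\psi=\nabla_a\psi-\frac13\sigma_aD\psi$.

There are four cases. In all but the third, $\nabla S=0$ almost everywhere.

\medskip
\noindent\textit{Case 1: points of $T$ where $h_3$ is not active.} Here only $h_1$ is active and $\chi_\beta=1$. The equation says that $\sigma_c(\ba-\ba_\Omega)_c=(\chi(y)-1)\sigma_c(\ba_\Omega)_c$, which has norm at most $C|\Omega||y|$. So $Q(\ba-\ba_\Omega)\geq|\ba-\ba_\Omega|^2-C\Omega^2|y|^2$, and the estimate follows from (\ref{rotineq}) and (\ref{verr}).

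\medskip
\noindent\textit{Case 2: points of $T$ where $h_3$ is active.} Since $\beta\leq h_1$, the number $N$ is comparable to $1/\beta$. If $h_1$ is active too, then $\tilde G_1=\beta\psi+O(|\psi|)$. In any case $|D\psi-\frac32\beta\psi|\leq\beta|\psi|$, and (\ref{cone}) is at least $N\mu+cN(|\bd|^2+\beta^2)$. By Proposition \ref{rot},
\begin{gather*}
 |\dv\Delta-Z'\cdot j|\leq C|\Omega|N(1+|\bd|^2),\\
 |\nabla\chi_\beta|\,|\Delta-v\Delta'|\leq\frac C{\delta\beta}N(\beta^2+|\bd|^2).
\end{gather*}
These terms are absorbed, and (\ref{verr}) takes care of the rest.

\medskip
\noindent\textit{Case 3: points where $2\beta N\leq(1-2\delta)\kappa$.} Here $\chi_\beta=0$ and $D\psi=\beta\psi$, so
\[
 \dv\Theta\geq N\mu+2|\mathring\nabla\psi|^2+(\tfrac83\beta^2-3)N .
\]
From $\sigma_a\mathring\nabla_a\psi=0$ we get $|\mathring\nabla_e\psi|^2\leq\frac23|\mathring\nabla\psi|^2$ for every unit vector $e$. Hence
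\[
 |\nabla S|\leq2\beta|\nabla N|\leq\tfrac43\beta^2N+4\beta\sqrt{\tfrac23}\,|\mathring\nabla\psi||\psi|\leq\tfrac83\beta^2N+2|\mathring\nabla\psi|^2 ,
\]
and the estimate follows.

\medskip
\noindent\textit{Case 4: all other points.} Here $\psi\notin\cT$, so $\Theta=2W+2Y$. If $\chi_\beta<1$, only $h_3$ is active, and (\ref{cone}) is at least $N\mu$. Otherwise each active $\tilde G_i$ is the spinor $G$ of $\Phi_i$. The active $\Phi_i$ have the same value, so we can apply Lemma \ref{ident} with that value and with the convex combination of their gradients. The equation gives $Q(\nabla\psi-B^t)=|\nabla\psi-B^t|^2$. As $\cH$ is concave in the gradient,
\[
 \dv\Theta\geq N\mu+2|\nabla\psi-B^t|^2+N\sum t_i\cH[\Phi_i].
\]
Outside $\cT$ each $\cH[\Phi_i]$ is at least $c$, by Proposition \ref{phi}, Lemma \ref{trunc} and $\cH[\Phi_3]=3(\beta^2-1)$.
\end{proof}

\begin{theorem}\label{free}
Given $I$, there is $\Omega_0>0$ such that (\ref{freeineq}) holds for all $r_0\in I$, all $|\Omega|\leq\Omega_0$ and all admissible data. If equality holds, then there is an open set in $M$, with compact complement, on which $(g,k)$ is isometric to the open Kerr anti-de Sitter exterior with parameters $(r_0,\Omega)$.
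\end{theorem}

\begin{proof}
On $\partial M$, formula (\ref{bdry}) and the boundary condition give $2W\cdot\nu=|H|N$. Also $Y\cdot\nu=\min_i\Phi_i$ with $w=0$. By Proposition \ref{phi} $b)$ and $C_0\geq\kappa$, we have $2Y\cdot\nu\geq S$ everywhere on $\partial M$, and $2Y\cdot\nu\geq S+cN$ where $N\geq1$. The field $\bar\Delta$ vanishes on $\partial M\cap\{N\leq2\}$ and is bounded by $C|\Omega|N$.

Now integrate Lemma \ref{pointwise} and use Propositions \ref{flux} and \ref{cut}:
\[
 \mathcal F\geq c\,\cR+c\int_M\cE-C|\Omega|\cR+(1-2\beta^{-2})\Bigl(\int_M|\nabla S|+\int_{\partial M}S\Bigr).
\]
The constants $c$ and $C$ depend only on $I$, so we can choose $\Omega_0$ with $C\Omega_0\leq c$. The function $S$ equals $(1-2\delta)\kappa$ outside a compact set. By (\ref{coarea}),
\begin{equation}\label{final}
 \mathcal F\geq(1-2\beta^{-2})(1-2\delta)\kappa A+c\int_M\cE .
\end{equation}
Letting $\beta\to\infty$ and then $\delta\to0$ gives $\mathcal F\geq\kappa A$, which is (\ref{freeineq}).

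Suppose that equality holds. Choose $\delta_i\to0$ and $\beta_i\to\infty$ as above, with solutions $\psi_i$. By (\ref{final}), $\cE_i\to0$ in $L^1$. Fix $s>0$, and let $\tilde\psi_i=(1-\chi_1(N_i/s))\psi_i$, where $N_i=|\psi_i|^2$. For large $i$, $h_3$ is not active on $\{N_i\geq s\}$, and there
\[
 |\nabla\psi_i|\leq C_s|\psi_i|+\sqrt{\cE_i},\qquad |D\psi_i|\leq C_s|\psi_i| .
\]
The proof of (\ref{growth}) then gives
\[
 |L(\tilde\psi_i-\psi_\infty)|\leq1.3\,|\tilde\psi_i-\psi_\infty|+\mathfrak e_s+C_s\sqrt{\cE_i},
\]
with $\mathfrak e_s\in L^2$ independent of $i$. By (\ref{Linv}), $\tilde\psi_i-\psi_\infty$ is bounded in $H^1$.

Passing to a diagonal subsequence as $s\to0$, we may assume that $\psi_i$ converges almost everywhere to some $\psi$, that each truncation converges weakly in $H^1_{loc}$, and that $\cE_i\to0$ almost everywhere. Since $\cE_i\geq N_i$ on $\{N_i\geq s\}\setminus T$, the limit satisfies $\psi\in\cT$ and $\bd=0$ almost everywhere on $O=\{\psi\neq0\}$.

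In particular $|\nabla N|\leq C(1+N)$. So $N$ is locally Lipschitz, $O$ is open, and $\psi$ is smooth on $O$ by the equation $\nabla\psi=B+|\psi|\ba_\Omega$. The condition $\bd=0$ says that $F:O\to M_0\setminus\partial M_0$ is a local isometry that carries $k$ to $k^\Omega$. On $\partial M$ we have both $w=0$ and $w=f(N)$, so $N=0$ there. At infinity $N\to\infty$, by the gradient bound and because the truncations differ from $\psi_\infty$ by a spinor in $L^2$.

Hence $M\setminus O$ is compact and $F$ is proper, so $F$ is a covering map. Its target is simply connected, and each component of $O$ contains a neighborhood of infinity. Therefore $F$ is an isometry.
\end{proof}

\begin{theorem}\label{penrose}
Given a compact interval $I\subset(1,+\infty)$, there is $J_0>0$ such that every admissible data set with $r_A=\sqrt{A/4\pi}\in I$ and $|J|\leq J_0$ satisfies
\[
 E\ \geq\ \sqrt{\tfrac14\,(r_A+r_A^3)^2+\bigl(1+r_A^{-2}\bigr)J^2}.
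\]
The Kerr anti-de Sitter exterior with area $A$ and angular momentum $J$ attains equality. Every data set that attains equality is, outside a compact set, isometric to the interior of that exterior.
\end{theorem}

\begin{proof}
Take a compact interval $I'\subset(1,+\infty)$ whose interior contains $I$, and let $\Omega_0$ be given by Theorem \ref{free} for $I'$. The map $(r_0,\Omega)\mapsto(\sqrt{A_\Omega/4\pi},J_\Omega)$ is the identity on $\{\Omega=0\}$, and it is a local diffeomorphism there because $\partial J_\Omega/\partial\Omega>0$. So there is $J_0>0$ such that the image of $I'\times[-\Omega_0,\Omega_0]$ contains $I\times[-J_0,J_0]$.

Given the data, choose $(r_0,\Omega)$ with $A_\Omega=A$ and $J_\Omega=J$. Then (\ref{freeineq}) reads $E\geq E_\Omega$, and $E_\Omega$ is the right-hand side of the stated inequality. The equality case is that of Theorem \ref{free}.
\end{proof}

\begin{remark}
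Theorem \ref{free} also improves (\ref{pen0}) for every larger angular momentum. If $r_A\in I$ and $|J|>J_0$, choose the model with area $A$ and angular momentum $\pm J_0$, of the sign of $J$. Then $E\geq E_\Omega+|\Omega|(|J|-J_0)$.
\end{remark}

\begin{thebibliography}{GHIW}

\bibitem[A]{A} L. Ambrozio, \textit{On perturbations of the Schwarzschild anti-de Sitter spaces of positive mass}, Comm. Math. Phys. 337 (2015), 767--783.

\bibitem[BC]{BC} R. Bartnik and P. Chru\'sciel, \textit{Boundary value problems for Dirac-type equations}, J. Reine Angew. Math. 579 (2005), 13--73.

\bibitem[B]{B} H. Bray, \textit{Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. 59 (2001), 177--267.

\bibitem[CCK]{CCK} M. Caldarelli, G. Cognola and D. Klemm, \textit{Thermodynamics of Kerr--Newman--AdS black holes and conformal field theories}, Classical Quantum Gravity 17 (2000), 399--420.

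\bibitem[CH]{CH} P. Chru\'sciel and M. Herzlich, \textit{The mass of asymptotically hyperbolic Riemannian manifolds}, Pacific J. Math. 212 (2003), 231--264.

\bibitem[CMT]{CMT} P. Chru\'sciel, D. Maerten and P. Tod, \textit{Rigid upper bounds for the angular momentum and centre of mass of non-singular asymptotically anti-de Sitter space-times}, J. High Energy Phys. 11 (2006), 084.

\bibitem[DG]{DG} S. Dain and M. E. Gabach-Clement, \textit{Geometrical inequalities bounding angular momentum and charges in General Relativity}, Living Rev. Relativ. 21 (2018), 5.

\bibitem[GPP1]{GPP1} G. Gibbons, M. Perry and C. Pope, \textit{The first law of thermodynamics for Kerr--anti-de Sitter black holes}, Classical Quantum Gravity 22 (2005), 1503--1526.

\bibitem[GPP2]{GPP2} G. Gibbons, M. Perry and C. Pope, \textit{Bulk/boundary thermodynamic equivalence, and the Bekenstein and cosmic-censorship bounds for rotating charged AdS black holes}, arXiv:hep-th/0506233.

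\bibitem[G]{G} I. Glicksberg, \textit{A further generalization of the Kakutani fixed point theorem, with application to Nash equilibrium points}, Proc. Amer. Math. Soc. 3 (1952), 170--174.

\bibitem[GHIW]{GHIW} S. Green, S. Hollands, A. Ishibashi and R. Wald, \textit{Superradiant instabilities of asymptotically anti-de Sitter black holes}, Classical Quantum Gravity 33 (2016), 125022.

\bibitem[HP]{HP} S. Hawking and D. Page, \textit{Thermodynamics of black holes in anti-de Sitter space}, Comm. Math. Phys. 87 (1983), 577--588.

\bibitem[HR]{HR} S. Hawking and H. Reall, \textit{Charged and rotating AdS black holes and their CFT duals}, Phys. Rev. D 61 (2000), 024014.

\bibitem[HT]{HT} M. Henneaux and C. Teitelboim, \textit{Asymptotically anti-de Sitter spaces}, Comm. Math. Phys. 98 (1985), 391--424.

\bibitem[H]{H} M. Herzlich, \textit{A Penrose-like inequality for the mass of Riemannian asymptotically flat manifolds}, Comm. Math. Phys. 188 (1997), 121--133.

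\bibitem[HW]{HW} S. Hollands and R. Wald, \textit{Stability of black holes and black branes}, Comm. Math. Phys. 321 (2013), 629--680.

\bibitem[HSW]{HSW} L.-H. Huang, R. Schoen and M.-T. Wang, \textit{Specifying angular momentum and center of mass for vacuum initial data sets}, Comm. Math. Phys. 306 (2011), 785--803.

\bibitem[HI]{HI} G. Huisken and T. Ilmanen, \textit{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001), 353--437.

\bibitem[KK]{KK} M. Khuri and J. Kopi\'nski, \textit{Asymptotically hyperbolic Einstein constraint equations with apparent horizon boundary and the Penrose inequality for perturbations of Schwarzschild-AdS}, Classical Quantum Gravity 40 (2023), arXiv:2209.01234.

\bibitem[LG]{LG} L. L. de Lima and F. Gir\~ao, \textit{An Alexandrov--Fenchel-type inequality in hyperbolic space with an application to a Penrose inequality}, Ann. Henri Poincar\'e 17 (2016), 979--1002.

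\bibitem[N]{N} A. Neves, \textit{Insufficient convergence of inverse mean curvature flow on asymptotically hyperbolic manifolds}, J. Differential Geom. 84 (2010), 191--229.

\bibitem[O1]{O1} OpenAI, \textit{The Penrose inequality for maximal asymptotically hyperbolic initial data}, preprint, October 2026, github.com/openai/math.

\bibitem[O2]{O2} OpenAI, \textit{The nonmaximal anti-de Sitter Penrose inequality and original-data rigidity}, preprint, October 2026, github.com/openai/math.

\bibitem[O3]{O3} OpenAI, \textit{The Kerr--Newman Penrose inequality for axisymmetric electrovacuum exteriors}, preprint, October 2026, github.com/openai/math.

\bibitem[RT]{RT} T. Regge and C. Teitelboim, \textit{Role of surface integrals in the Hamiltonian formulation of general relativity}, Ann. Physics 88 (1974), 286--318.

\bibitem[T]{T} P. Townsend, \textit{Positive energy and the scalar potential in higher dimensional (super)gravity theories}, Phys. Lett. B 148 (1984), 55--59.

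\bibitem[W]{W} X. Wang, \textit{The mass of asymptotically hyperbolic manifolds}, J. Differential Geom. 57 (2001), 273--299.

\bibitem[Wi]{Wi} E. Witten, \textit{A new proof of the positive energy theorem}, Comm. Math. Phys. 80 (1981), 381--402.

\end{thebibliography}

\end{document}
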